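\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{\noindent\emph{Proof.} }{\ \rule{2mm}{2mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\epsilon}

\begin{document}
\title{Curvature pinching in the quasi-isometry classes of negatively curved homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that complex and quaternionic hyperbolic spaces of large dimension are bilipschitz to manifolds of almost constant curvature. Within the quasi-isometry class of $\C H^m$, the sectional curvature can be confined to $[-\kappa^2,-1]$ for every $\kappa>m/(m-1)$, and for no $\kappa<(m+1)/m$. For the negatively curved spaces $\R\ltimes_M\R^n$ we determine the optimal $\kappa$ exactly. It is better than that of any left invariant metric as soon as the eigenvalues of $M$ have three distinct absolute values.
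\end{abstract}

\section{Introduction}

By a theorem of Heintze \cite{H}, a homogeneous manifold of negative curvature is isometric to a group $G=\R\ltimes N$ with a left invariant metric. Here $N$ is simply connected and nilpotent, and $\R$ acts through $e^{tA}$ for a derivation $A$ whose eigenvalues have real parts
$$\alpha_1\geq\cdots\geq\alpha_d>0,\qquad d=\dim N.$$
We assume $d\geq2$. When $N$ is abelian and $M=e^A$, this is the space $G_M$ of Dymarz and Peng \cite{DP}, who showed that bilipschitz maps of its boundary preserve the flag of foliations determined by $M$. Xie \cite{X} proved that the ratios $\alpha_i/\alpha_j$ are quasi-isometry invariants of $G_M$.

In this paper we ask how much such invariants say about curvature. Call a complete simply connected Riemannian manifold \emph{$\kappa$-pinched} if its sectional curvature lies in $[-\kappa^2,-1]$, and set
$$\kappa(G)=\inf\{\kappa : G \mbox{ is quasi-isometric to a $\kappa$-pinched manifold}\}.$$
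Finding $\kappa(G)$ is Pansu's optimal pinching problem \cite{P2}. Comparison of Jacobi fields shows that a left invariant metric cannot do better than $\alpha_1/\alpha_d$. Pansu obtained lower bounds for $\kappa(G)$ from conformal dimension \cite{P1} and from $L^p$-cohomology \cite{P2}. The latter give $\kappa(G_M)=\alpha_1/\alpha_d$ when $M$ is diagonal with two eigenvalues. We solve the problem for every $G_M$.

\begin{thm}\label{general}
For every group $G$ as above,
$$\kappa(G)\leq\max_{1\leq k<d}\ \frac{(\alpha_1+\cdots+\alpha_k)/k}{(\alpha_{k+1}+\cdots+\alpha_d)/(d-k)},$$
and equality holds when $N$ is abelian.
\end{thm}

The right side is smaller than $\alpha_1/\alpha_d$ whenever the $\alpha_i$ take at least three values. For the exponents $(3,2,1)$ it is $5/2$.

The motivating examples in \cite{P2} are the rank one symmetric spaces of nonconstant curvature, whose symmetric metrics have $\kappa=2$ in every dimension. Our main result is that for the complex and quaternionic families $\kappa(G)$ tends to $1$ with the dimension.

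\begin{thm}\label{rankone}
For $m\geq2$,
$$\frac{m+1}{m}\leq\kappa(\C H^m)\leq\frac{m}{m-1}.$$
For $m\geq13$,
$$1+\frac{3}{2m+1}\leq\kappa(\HH H^m)\leq1+\frac{1}{\lfloor (m-4)/9\rfloor}.$$
\end{thm}

Thus $\kappa(\C H^m)=1+1/m+O(1/m^2)$. In both theorems, every $\kappa$ larger than the upper bound is realized by a smooth $\kappa$-pinched metric that is \emph{bilipschitz} to the homogeneous one. In contrast, Hern\'andez \cite{He} and Yau and Zheng \cite{YZ} showed that no metric on $\C H^m$ with $\kappa<2$ is invariant under a cocompact lattice.

We do not determine $\kappa(\C H^m)$ exactly, and for $m=2$ our upper bound is the trivial one. That case is the subject of the preprint \cite{P3}, which we do not use.

\subsection{Outline}
In Section \ref{two} we reduce the upper bounds to the construction of expanding diffeomorphisms of $N$ with bunched singular values. We also prove the lower bounds there. These are obtained by Pansu's method \cite{P2}, and the new content of the paper lies in the upper bounds. In Section \ref{three} we prove Theorem \ref{general}, and in Section \ref{four} we prove Theorem \ref{rankone}.

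Both constructions use fast oscillations in the manner of Nash \cite{N} and Gromov \cite{G1}. The algebraic correction of horizontality errors in Section \ref{four} goes back to Gromov \cite{G2}. Alternating dilations with bounded modifications that produce horizontal curves is an idea used by Wenger and Young \cite{WY} to construct H\"older maps. Here the modifications have to be diffeomorphisms.

\section{The space $G$ and its pinching}\label{two}

Fix an inner product on the Lie algebra $\n$ and identify all tangent spaces of $N$ with $\n$ by left translation. A vector field is then a map $N\to\n$, and the derivative of a diffeomorphism is a map $N\to GL(\n)$. We give $G=N\times\R$ the metric $dt^2+|e^{tA}dp|^2$. It is left invariant, so it is bilipschitz to every other left invariant metric. Put $Q=\operatorname{tr}A$. For $B\in GL(\n)$ let
$$s_1(B)\geq\cdots\geq s_d(B)$$
be the logarithms of the singular values of $B$.

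\subsection{Map definitions}\label{defs}

\noindent{\bf Tame maps.} A smooth map from $N$ to a vector space is \emph{tame} if it is bounded, and so is each of its iterated derivatives along left invariant vector fields. If the map depends on an auxiliary parameter, derivatives in that parameter are included.\medskip

\noindent{\bf Admissible maps.} A map $g:N\to N$ is \emph{admissible} if $g=g_1$ for a family
$$g_s(p)=p\exp u(s,p),\qquad 0\leq s\leq1,$$
where $u$ is tame, $u(0,\cdot)=0$, and $\det Dg_s$ has a positive lower bound. Each $g_s$ is a proper local diffeomorphism of $N\simeq\R^d$, hence a diffeomorphism. Admissible maps are closed under composition and under conjugation by $e^{tA}$. They and their inverses preserve tameness of functions and vector fields.\medskip

\noindent{\bf Colored covers.} Given $0<r\leq1$, choose a maximal $r$-separated set of \emph{centers} $o\in N$. The balls $B(o,r)$ cover $N$. The balls $B(o,3r)$ can be given $c_0$ colors so that balls of one color are disjoint, with $c_0$ independent of $r$. We write $\chi_o$ for left translates of a fixed cutoff function, supported in $B(o,3r)$ and equal to $1$ on $B(o,2r)$.

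\subsection{Pinched metrics from expanding maps}

\begin{prop}\label{metric}
For $1<\kappa_0<\kappa$ there is $s_0$ with the following property. Suppose that $f=e^{TA}\circ g$, where $T>0$ and $g$ is admissible, and that everywhere on $N$
$$s_d(Df)\geq s_0,\qquad s_1(Df)\leq\kappa_0\,s_d(Df).$$
Then $G$ carries a $\kappa$-pinched metric bilipschitz to the homogeneous one.
\end{prop}

\begin{proof}
Choose $1<a<a'$ and $\kappa_0a'<b<\kappa$. Choose $\e>0$ so that $b'=a+(1+\e)(b-a)<\kappa$. Let $\rho:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$, with $0\leq\rho'\leq1+\e$. Smoothing the bounded, uniformly continuous function $s_d(Df)/a'$ by convolution gives a tame function $\tau$ with
$$a\tau\leq s_d(Df)\leq s_1(Df)\leq b\tau.$$
The symmetric operator $L=(2\tau)^{-1}\log(Df^{\top}Df)$ is tame and has spectrum in $[a,b]$. On the slab $W=\{(p,s):0\leq s\leq\tau(p)\}$ consider the metric
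$$\big(ds-\rho(s/\tau)\,d\tau\big)^2+R^2|e^{H(p,s)}dp|^2,\qquad H=as\,I+\tau\rho(s/\tau)(L-aI),$$
where $R$ is a large constant. Near the bottom it equals $ds^2+R^2e^{2as}|dp|^2$. Near the top it has the same expression in the coordinates $(f(p),s-\tau(p))$. We may therefore glue copies of $W$ indexed by $\mathbb Z$, identifying $(p,\tau(p))$ in each with $(f(p),0)$ in the next. Call the resulting Riemannian manifold $Y$.

In the same way $G$ is glued from copies of $N\times[0,T]$ by the map $e^{TA}$. Let $t_\tau:[0,\tau]\to[0,T]$ be a smooth family of increasing diffeomorphisms with slope one near both ends. The map
$$(p,s)\mapsto\big(g_{\rho(s/\tau(p))}(p),\,t_{\tau(p)}(s)\big)$$
and its inverse have bounded derivative, and it respects the gluings. So $Y$ is bilipschitz diffeomorphic to $G$.

To estimate the curvature over a point $p_0$, use the coordinates $p=p_0\exp(v/R)$. As $R\to\infty$ the metric converges in $C^2$ near $v=0$, uniformly in $p_0$, to
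$$ds^2+\sum_i e^{2h_i(s)}dv_i^2.$$
Here the $v_i$ diagonalize $L(p_0)$ and the $h_i(s)$ are the eigenvalues of $H(p_0,s)$. The curvature operator of this metric is diagonal, with entries $-h_i'h_j'$ for $i\neq j$ and $-(h_i')^2-h_i''$. We have $a\leq h_i'\leq b'$ and $|h_i''|\leq (b-a)\|\rho''\|_\infty/\tau$, where $\tau\geq s_0/b$. For $s_0$ large, all entries lie in a fixed compact subinterval of $(-\kappa^2,-1)$. Then $Y$ is $\kappa$-pinched for $R$ large.
\end{proof}

\subsection{The lower bound}

The derivation $A$ induces a derivation $A^*$ of the algebra of left invariant forms on $N$, commuting with the exterior derivative. A \emph{weight in degree $k$} is the real part of an eigenvalue of $A^*$ on $H^k(\n,\C)$. By Poincar\'e duality, $w$ is a weight in degree $k$ exactly when $Q-w$ is a weight in degree $d-k$. The next proposition is a direct form of Pansu's argument with torsion in $L^p$-cohomology.

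\begin{prop}\label{lower}
If $w$ is a weight in degree $k$, where $1\leq k<d$, then
$$\kappa(G)\geq\frac{w/k}{(Q-w)/(d-k)}.$$
\end{prop}

\begin{proof}
Let $q=Q/w$ and $q'=Q/(Q-w)$. If the conclusion fails, then $G$ is quasi-isometric to a $\kappa$-pinched manifold $Y$ with $(q-1)k\kappa<d-k$. Averaging by centers of mass makes the quasi-isometry $F:Y\to G$ and its quasi-inverse smooth and Lipschitz. Geodesic homotopies show that they are proper homotopy inverses. Hence $\dim Y=d+1$ and $\deg F=\pm1$.

We claim that compactly supported forms $\beta,\beta'$ on $Y$, of degrees $k$ and $d-k$, satisfy
\begin{equation}\label{link}
\Big|\int\beta\wedge d\beta'\Big|\leq C\|d\beta\|_q\|d\beta'\|_{q'}.
\end{equation}
Fix $\kappa'>\kappa$ with $\e=d-k-(q-1)k\kappa'>0$. Let $\Omega$ be the exterior of a large closed ball that misses both supports, so large that the concentric spheres in $\Omega$ have principal curvatures in $[1,\kappa']$. Let $\xi$ be the outward radial field and $\phi_s$ its flow. On $\Omega$, Cartan's formula shows that $\beta$ differs from $-\int_0^\infty\phi_s^*\iota_\xi d\beta\,ds$ by an exact form. The logarithmic growth rate of $k$-vectors tangent to the spheres is at most the sum of the $k$ largest principal curvatures, and that of volume is the sum of all of them. Therefore
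$$|\phi_s^*\iota_\xi d\beta|^q\leq e^{-\e s}\,(|d\beta|^q\circ\phi_s)\operatorname{Jac}\phi_s.$$
Integrating and applying H\"older's inequality proves (\ref{link}). Pulling back by $F$, we obtain (\ref{link}) on $G$ as well, provided the pointwise norms on the right are replaced by their suprema over unit balls.

By Poincar\'e duality there are closed left invariant complex forms $\sigma,\sigma'$ on $N$, of degrees $k$ and $d-k$, with $\sigma\wedge\sigma'\neq0$, that are generalized eigenvectors of $A^*$ for $\mu$ and $Q-\mu$, where $\operatorname{Re}\mu=w$. The forms
$$\sigma(t)=e^{t(A^*-\mu)}\sigma,\qquad\sigma'(t)=e^{t(A^*-Q+\mu)}\sigma'$$
are polynomials in $t$ of degree less than $2^d$. At height $t$ their norms are constant multiples of $e^{-Qt/q}$ and $e^{-Qt/q'}$. Also $\sigma(s)\wedge\sigma'(t)=P(s-t)\,\mathrm{vol}_N$ for a nonzero polynomial $P$.

Choose $\varphi,\psi\in C_c^\infty(\R)$, orthogonal to all polynomials of degree less than $2^d$, with
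$$\iint_{s<t}\varphi(s)\psi(t)(s-t)^{\deg P}\,ds\,dt\neq0.$$
This is possible because for $\varphi\neq0$ the integral in $s$ is not a polynomial in $t$. Let $\chi\neq0$ be a cutoff function on $N$, and set
$$\beta=\chi(e^{-RA}p)\int_{-\infty}^t\varphi(s/T)\sigma(s)\,ds,\qquad
\beta'=\chi(e^{-RA}p)\int_{-\infty}^t\psi(s/T)\sigma'(s)\,ds.$$
These forms on $G$ have compact support. Fix $T$, divide (\ref{link}) by $e^{QR}$, and let $R\to\infty$. The terms containing derivatives of $\chi$ disappear. Since the volume element of $G$ is $e^{Qt}\,dt\,\mathrm{vol}_N$, the right side becomes $O(T^{1/q}T^{1/q'})=O(T)$. The left side becomes the absolute value of a polynomial in $T$ of degree $2+\deg P$. For large $T$ this is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{three}

If $N$ is abelian then $\alpha_1+\cdots+\alpha_k$ is a weight in degree $k$, so Proposition \ref{lower} gives the lower bound. For the upper bound, write
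$$S_i(B)=s_1(B)+\cdots+s_i(B)=\log\|\Lambda^iB\|,\qquad\gamma_i(B)=s_i(B)-s_{i+1}(B).$$
We call the $\gamma_i$ the \emph{gaps} of $B$. The following lemma lowers one of the sums $S_i$ wherever two gaps are large, and raises none of them appreciably. Which sum is lowered depends on the point.

\begin{lemma}\label{gaps}
There is a constant $C$, depending only on $N$ and its metric, with the following property. Let $1\leq j<k<d$, let $a\geq1$, and let $B:N\to GL(\n)$ and its matrix inverse be tame. Then there is an admissible map $h$ such that, for all $p$, the matrix $B'(p)=B(h(p))Dh(p)$ satisfies:
\begin{enumerate}
\item $S_i(B'(p))\leq S_i(B(p))+C$ for all $i$, and $|S_d(B'(p))-S_d(B(p))|\leq C$;
\item if $\gamma_j(B(p))$ and $\gamma_k(B(p))$ are at least $Ca$, then $S_i(B'(p))\leq S_i(B(p))+C-a$ for $i=j$ or $i=k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a colored cover of small radius $r$. Call a center $o$ \emph{active} if $\gamma_j(B(o))$ and $\gamma_k(B(o))$ are at least $(c_0+2)a$. For such a center write $\n=V_1\oplus V_2\oplus V_3$, where the summands are spanned by the eigenvectors of $B(o)^\top B(o)$ with indices in $[1,j]$, $[j+1,k]$ and $[k+1,d]$. Let $P_o$ act on them by $e^a,1,e^{-a}$. Choose unit vectors $e_i\in V_i$ and put $\nu=e_1+e_2+e_3$.

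Fix smooth periodic functions $\varphi,\psi$ of period one and mean one, with $\varphi\psi=0$. The function
$$b=(\varphi-1)e_1+(\psi-\varphi)e_2+(1-\psi)e_3$$
is orthogonal to $\nu$ and has a periodic primitive $\hat b$. The matrices $E=I+\chi_o\,b\,\nu^\top$ are uniformly bounded and have determinant one. Where $\chi_o=1$, their principal minors on $V_1$ and $V_1\oplus V_2$ are $\varphi$ and $\psi$. Thus one of these two minors vanishes.

If $o$ has color $l\in\{1,\ldots,c_0\}$, set $K=P_o^{c_0+1-l}$. In the coordinates $o\exp v$ on $B(o,3r)$ consider the map
$$v\mapsto v+\omega^{-1}\chi_o\,K^{-1}\hat b\big(\omega\langle\nu,Kv\rangle\big).$$
Its derivative is $K^{-1}EK+O(1/\omega)$. The maps of color $l$, extended by the identity, define a map $h_l$. For large $\omega$ it is admissible, as one sees by replacing $\chi_o$ with $s\chi_o$. Let $h=h_1\circ\cdots\circ h_{c_0}$.

Below, $o(1)$ denotes a quantity that tends to zero, uniformly in $p$, if we first take $r$ small and then $\omega$ large. If no active center is within $4r$ of $p$, then $B'(p)=B(p)$. Otherwise define $P$ from $B(p)$ as we defined $P_o$ from $B(o)$. By uniform continuity $P_o=P+o(1)$ for all active centers within $4r$ of $p$. The chain rule gives
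\begin{equation}\label{product}
B'(p)=B_0\,E_1P\,E_2P\cdots E_{c_0}P+o(1),\qquad B_0=B(p)P^{-c_0},
\end{equation}
where each $E_l$ is the identity or one of the matrices $E$ above. The gaps of $B_0$ at $j$ and $k$ are at least $a$, and $S_i(B_0)+c_0S_i(P)=S_i(B(p))$ for every $i$. Submultiplicativity of $\|\Lambda^i\cdot\|$ proves the first assertion.

For the second, take $C\geq c_0+3$. A center within $r$ of $p$ is then active. If its color is $l$, one of the two principal minors of $E_l$ is $o(1)$. Let $i\in\{j,k\}$ be the size of that minor, and let $e$ be the unit $i$-vector of the corresponding subspace for $B(p)$. After division by their norms, $\Lambda^iP$ and $\Lambda^iB_0$ are within $e^{-a}$ of $ee^\top$ and $e'e^\top$ respectively, for some unit vector $e'$. Since $e^\top(\Lambda^iE_l)e=o(1)$, we get
$$\|\Lambda^i(XE_lP)\|\leq C'e^{-a}\|\Lambda^iX\|\,\|\Lambda^iP\|\qquad\mbox{for }X=B_0\mbox{ and }X=P.$$
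Inserting this in (\ref{product}) finishes the proof.
\end{proof}

\noindent{\bf Iteration.} Let $T$ be large and $a=\sqrt T$. We have $S_i(e^{TA})=T(\alpha_1+\cdots+\alpha_i)+O(\log T)$. Start with $f_0=e^{TA}$. A \emph{step} replaces $f_m$ by $f_{m+1}=f_m\circ h$, where $h$ is given by Lemma \ref{gaps} for $B=Df_m$. A \emph{round} consists of one step for each pair $j<k$. Perform $\lceil C_1\sqrt T\rceil$ rounds, with $C_1$ a large constant, and call the result $f$.

Fix $p$. Each sequence $S_i(Df_m(p))-Cm$ is nonincreasing. It starts at $O(T)$, and it stays above $-2Cm$ because $S_i\geq (i/d)S_d$. If $C_1$ and then $T$ are large enough, there is therefore a round during which the sum of these sequences drops by less than $a$. In that round the hypothesis of the second assertion of Lemma \ref{gaps} never holds at $p$, and every gap varies by $O(a)$. So at the start of that round all gaps but at most one, say $\gamma_k$, are $O(\sqrt T)$.

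At that moment $s_1=S_k/k+O(\sqrt T)$ and $s_d=(S_d-S_k)/(d-k)+O(\sqrt T)$. Between any two steps, each $S_i$ rises by at most $O(\sqrt T)$ and $S_d$ changes by $O(\sqrt T)$. Since $s_1=S_1$ and $s_d=S_d-S_{d-1}$, we conclude that
$$s_1(Df(p))\leq T\,\frac{\alpha_1+\cdots+\alpha_k}{k}+O(\sqrt T),\qquad
s_d(Df(p))\geq T\,\frac{\alpha_{k+1}+\cdots+\alpha_d}{d-k}-O(\sqrt T).$$
The index $k$ depends on $p$, but the constants do not. Proposition \ref{metric} now proves Theorem \ref{general}.

\section{Application: Rank one symmetric spaces}\label{four}

In this section $\n=\n_1\oplus\n_2$, where $\n_2=[\n_1,\n_1]$ is central, and $A$ acts on $\n_i$ as multiplication by $i$. Vectors in $\n_1$ are called \emph{horizontal}. The spaces $\C H^{n+1}$ and $\HH H^{n+1}$ correspond to $\n_1=\C^n$ and $\n_1=\HH^n$, with bracket $[u,v]=\operatorname{Im}\sum\bar u_iv_i$.\medskip

\noindent{\bf The lower bounds.} Suppose the complexification of $\n_1$ contains an abelian subalgebra of dimension $j$. A product of $j$ closed invariant $1$-forms that is nonzero on this subalgebra is not exact in the Lie algebra complex. So $j$ is a weight in degree $j$, and $Q-j$ is a weight in degree $d-j$. Proposition \ref{lower} gives $\kappa(G)\geq(Q-j)/(d-j)$.

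For $\C H^m$ we have $(d,Q)=(2m-1,2m)$, and $\R^{m-1}$ is abelian. For $\HH H^m$ we have $(d,Q)=(4m-1,4m+2)$. In each quaternionic coordinate the complex vectors $1+\sqrt{-1}\,\mathbf i$ and $\mathbf j+\sqrt{-1}\,\mathbf k$ have zero bracket, so we may take $j=2m-2$. This proves both lower bounds in Theorem \ref{rankone}.\medskip

The dilation $\delta=e^{(\log\lambda)A}$ multiplies $\n_1$ by $\lambda$ and $\n_2$ by $\lambda^2$. To obtain the upper bounds we insert, between successive dilations, a diffeomorphism of bounded distortion that turns horizontal every direction which has already received the extra factor $\lambda$. No direction then receives it twice.

\subsection{Making vector fields horizontal}\label{horiz}

Let $Z_1,\ldots,Z_c$ be a basis of $\n_2$. We assume that some basis of $\n_1$ has all its brackets in the integer span of the $Z_a$. We also assume that, for some $r\geq c$, there are independent vectors
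$$X_{a,i},\ Y_{a,i}\in\n_1\qquad(1\leq a\leq c,\ 0\leq i\leq r)$$
with $[Y_{a,i},X_{a,i}]=Z_a$ and no other nonzero brackets among them. Let $\h$ be the subalgebra they generate. Complete them to a basis of $\n_1$, and let $x_{a,i}:N\to\R$ be the homomorphism dual to $X_{a,i}$. We write
$$x_a=(x_{a,1},\ldots,x_{a,r}),$$
omitting the index $0$, and define $X_a$ and $Y_a$ likewise. Let $\theta_a(v)$ be the $Z_a$-component of $v$, and let $vF$ denote the derivative of $F$ along $v$.

If $g(p)=p\exp(U(p)+\sum_a\zeta_a(p)Z_a)$ with $U$ horizontal, then the horizontal part of $Dg\,v$ is that of $v$ plus $vU$, and
\begin{equation}\label{theta}
\theta_a(Dg\,v)=\theta_a(v)+v\zeta_a+\theta_a\big([v,U]-\tfrac12[U,vU]\big).
\end{equation}

\noindent{\bf Fast maps.} Let $x:N\to\R$ be a nonzero homomorphism. A \emph{fast map with phase $x$} is a map
$$g(p)=p\exp\big(\omega^{-1/2}F_\omega(p,\omega x(p))\big),$$
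where $F_\omega$ takes values in the ideal $\ker dx$, is periodic in its last variable, and is tame uniformly in $\omega$. Then $x\circ g=x$, and the restriction of $Dg$ to $\ker dx$ is $I+O(\omega^{-1/2})$. The same holds with $sF_\omega$ in place of $F_\omega$. Hence fast maps are admissible for large $\omega$.\medskip

\noindent{\bf Framed tuples.} A \emph{framed $k$-tuple} consists of tame vector fields $v_1,\ldots,v_k$ with values in $\h$, together with tame maps $e_{a,1},\ldots,e_{a,r-k}:N\to\R^r$, such that for each $a$
$$|\det(v_1x_a,\ldots,v_kx_a,e_{a,1},\ldots,e_{a,r-k})|$$
has a positive lower bound. In Lemmas \ref{twist} and \ref{add}, all bounds for $g$ and for the new tuple depend only on the bounds for the given tuple.

\begin{lemma}\label{twist}
For every framed $k$-tuple there is an admissible map $g$ such that the fields $g_*v_j$ are horizontal and again form a framed $k$-tuple.
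\end{lemma}

\begin{proof}
Fix $a$ and drop it from the notation. By the determinant bound, the equations $\eta\cdot v_jx=u_j$, $1\leq j\leq k$, have a solution $\eta\in\R^r$ that is linear in the $u_j$ with tame coefficients. In particular $\theta(v_j)=\sum_{i=1}^rb_i\,v_jx_i$ for tame functions $b_i$ independent of $j$. To remove the $i$th term of this sum, put
$$U_0=\omega^{-1/2}\big(\sin(\omega x_i)X_0+2b_i\cos(\omega x_i)Y_0\big),\qquad g(p)=p\exp(U_0+\eta\cdot Y).$$
The vectors $Y_1,\ldots,Y_r$ commute with each other and with $X_0,Y_0$. So (\ref{theta}) contains no derivative of $\eta$, and reads
$$\theta(Dg\,v_j)=\theta(v_j)-b_i\,v_jx_i+u_j-\eta\cdot v_jx,\qquad
u_j=\theta([v_j,U_0])+\frac{v_jb_i}{2\omega}\sin(2\omega x_i).$$
Choose $\eta$ so that the last two terms cancel. Then $g$ is a fast map with phase $x_i$. It preserves all the maps $x_{a'}$, and it does not change $\theta_{a'}(v_j)$ for $a'\neq a$. Transport the tuple and the remaining coefficients by $g$, and repeat for every $i$ and every $a$.
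\end{proof}

\begin{lemma}\label{circle}
For each $b$ there is a tame function $h_b:N\to\C$ such that $|Z_bh_b|$ has a positive lower bound and $Z_ah_b=0$ for $a\neq b$.
\end{lemma}

\begin{proof}
By the integrality assumption, the quotient of $N$ by a suitable lattice and by the flows of the $Z_a$, $a\neq b$, is a principal circle bundle over a torus, with generator $Z_b$. Take a finite partition of unity $\chi_1,\chi_2,\ldots$ on the torus, with local fiber coordinates $t_l\in\R/\mathbb Z$. The function $\sum_l\chi_l\cos(2\pi lt_l)$ is nonconstant on every fiber. So for a large multiple $\psi$ of it, $e^{i\psi}$ maps every fiber onto the unit circle.

For each fiber the function
$$w\mapsto\int_{\rm fiber}\exp\operatorname{Re}(\bar we^{i\psi}),\qquad w\in\C,$$
is therefore proper with positive definite Hessian. Its minimum point $w$ depends smoothly on the fiber. At this point the vanishing of the gradient says that the nowhere zero function $e^{i\psi}\exp\operatorname{Re}(\bar we^{i\psi})$ has mean zero on the fiber. Let $h_b$ be its fiberwise primitive of mean zero, lifted to $N$.
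\end{proof}

\begin{lemma}\label{add}
Consider a framed $k$-tuple with $k+2c\leq r$. Suppose that all $|Z_be_{a,l}|$ are sufficiently small, in terms of the bounds for the tuple. Then there is an admissible map $g$ such that $g_*v_1,\ldots,g_*v_k,g_*Z_1,\ldots,g_*Z_c$ can be made a framed $(k+c)$-tuple.
\end{lemma}

\begin{proof}
Put
$$\xi_a=\sum_b\big((\operatorname{Re}h_b)\,e_{a,2b-1}+(\operatorname{Im}h_b)\,e_{a,2b}\big),\qquad g(p)=p\exp\Big(\e\sum_a\xi_a\cdot X_a\Big).$$
For small $\e$ this map is admissible. Write $Z_bh_b=u_b+iu_b'$. Then
$$(Dg\,v_j)x_a=v_jx_a+O(\e),\qquad (Dg\,Z_b)x_a=\e\big(u_be_{a,2b-1}+u_b'e_{a,2b}+O(\max_l|Z_be_{a,l}|)\big).$$
Complete these vectors by $-u_b'e_{a,2b-1}+u_be_{a,2b}$ for $1\leq b\leq c$ and by $e_{a,l}$ for $l>2c$. After division by $\e^c$, the new determinant is, up to sign and a small error, the old one multiplied by $\prod_b|Z_bh_b|^2$. So a fixed small $\e$ works.
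\end{proof}

\begin{prop}\label{steps}
Under the assumptions of this subsection, $\kappa(G)\leq1+1/\lfloor r/c\rfloor$.
\end{prop}

\begin{proof}
Let $\ell=\lfloor r/c\rfloor$ and let $\lambda$ be large. All bounds below are independent of $\lambda$. Let $\mathcal B$ be the unit ball of $\n$. For $1\leq j\leq\ell$ we construct a diffeomorphism $f_j$ and a framed $(j-1)c$-tuple of horizontal fields. The $v_i$ and $e_{a,l}$ will have first derivatives $O(1/\lambda)$, and we will have
\begin{equation}\label{ball}
C^{-1}\lambda^j\mathcal B\ \subset\ Df_j(p)\mathcal B\ \subset\ C\lambda^j\big(\mathcal B+\lambda\mathcal B_j\big).
\end{equation}
Here $\mathcal B_j$ is the set of combinations of the $v_i(f_j(p))$ and the $Z_a$ with coefficients in $[-1,1]$.

Start with $f_1=\delta$, no fields, and constant bases $e_{a,l}$. If $j<\ell$ then $(j-1)c+2c\leq r$. Lemmas \ref{add} and \ref{twist} give an admissible map $g_j$ that takes the $v_i$ and the $Z_a$ to a framed tuple of horizontal fields. Let $f_{j+1}=\delta\circ g_j\circ f_j$, and precompose the functions in this new tuple with $\delta^{-1}$. Their first derivatives become $O(1/\lambda)$. The derivative of $\delta$ multiplies horizontal vectors by $\lambda$, and it takes $\mathcal B$ to a set between $\lambda\mathcal B$ and $C\lambda(\mathcal B+\lambda\mathcal B_{j+1})$. This proves (\ref{ball}) for $j+1$.

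Now $f_\ell$ is $\delta^\ell$ composed with an admissible map, and
$$s_1(Df_\ell)\leq(\ell+1)\log\lambda+C,\qquad s_d(Df_\ell)\geq\ell\log\lambda-C.$$
Apply Proposition \ref{metric}.
\end{proof}

For $\HH H^m$ we have $c=3$. Take three disjoint blocks of $\lfloor(m-1)/3\rfloor$ quaternionic coordinates. In them let the $X_{a,i}$ be the real units, and let the $Y_{a,i}$ be their multiples by $\mathbf i$, $\mathbf j$ and $\mathbf k$ respectively. Then $r=\lfloor(m-4)/3\rfloor$, and Proposition \ref{steps} gives the quaternionic upper bound in Theorem \ref{rankone}.

\subsection{One more step in the complex case}

Let $G=\C H^{n+1}$. We may assume $n\geq2$. Here $c=1$ and $r=n-1$, so the preceding proof gives a map $f_{n-1}$ and horizontal fields $v_1,\ldots,v_{n-2}$ satisfying (\ref{ball}). We write $Z$ and $\theta$ for $Z_1$ and $\theta_1$.

\begin{lemma}\label{last}
For large $\lambda$ there is an admissible map $g$, with $Dg$ and $Dg^{-1}$ bounded independently of $\lambda$, such that $\theta(Dg\,Z)$ and all $\theta(Dg\,v_i)$ are $O(1/\lambda)$.
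\end{lemma}

Given the lemma, put $f=\delta\circ g\circ f_{n-1}$. By (\ref{ball}), the singular values of $Df$ lie between $\lambda^n/C$ and $C\lambda^{n+1}$. Proposition \ref{metric} gives $\kappa(\C H^{n+1})\leq(n+1)/n$, which completes the proof of Theorem \ref{rankone}.\medskip

\begin{proof}
We first freeze the fields. An orthonormal basis $X_1,\ldots,X_n$ of $\R^n\subset\n_1$ determines a basis $Y_1,\ldots,Y_n$ of $i\R^n$ with $[Y_i,X_j]=\delta_{ij}Z$, and dual homomorphisms $x_i$. Let a \emph{parameter} $\pi$ consist of such a basis and of vectors $w_3,\ldots,w_n\in\n_1$ for which the matrix $(w_jx_i)_{i,j\geq3}$ is invertible. Apply Gram--Schmidt to the $\R^n$-components of $v_1,\ldots,v_{n-2}$, followed by the framing vector and $X_{1,0}$, and reorder. This gives parameters $\pi(p)$ with $w_j=v_{j-2}(p)$. They lie in a compact set independent of $\lambda$ and have derivative $O(1/\lambda)$.

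For $\pi$ in a neighborhood of that compact set, we construct admissible maps $g_\pi$ that make the left invariant fields $Z,w_3,\ldots,w_n$ horizontal. These maps and their isotopies will be tame jointly in $(\pi,p)$. The map $g(p)=g_{\pi(p)}(p)$ then proves the lemma, since its derivative differs from that of $g_\pi$ by $O(1/\lambda)$, and likewise along the isotopy.

We build $g_\pi$ in four steps, each of which preserves $x_3,\ldots,x_n$. Write $v$ and $w_j$ for the current images of $Z$ and $w_j$. Throughout, $vx_i=0$ for $i\geq3$, and $(w_jx_i)_{i,j\geq3}$ has bounded inverse.

To keep derivatives in $\pi$ bounded, we fix a colored cover of radius one and support each fast map in the balls of a single color. On $B(o,3)$ we use $\phi=x_i-x_i(o)$ in place of the phase $x_i$, which does not affect admissibility. Functions are split among the colors by a partition of unity supported in the balls $B(o,3/2)$. Frequencies are taken so large that all the fast maps together move points by less than $1/4$.\medskip

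\noindent{\bf Step 1: Moving the center.} With $h$ as in Lemma \ref{circle} and $\e$ small, apply
$$p\mapsto p\exp\big(\e(\operatorname{Re}h)X_1+\e(\operatorname{Im}h)X_2\big).$$
Afterwards $|vx_1|+|vx_2|\geq2\e_1$ for some constant $\e_1>0$.\medskip

\noindent{\bf Step 2: Clearing the zeros of $vx_2$.} Call a point \emph{$\e$-good} if $\theta(v)=0$ or $|vx_2|\geq\e$ there. Points with $|vx_1|<\e_1$ are $\e_1$-good. For each color we apply a fast map with phase $x_1$. It will take the points that are currently $\e$-good, and the points of the balls $B(o,2)$ of this color with $|vx_1|\geq\e_1$, to points that are good for some smaller constant.

Let $\chi$ be a tame cutoff equal to $1$ on the latter set, supported in the balls of this color and in $\{|vx_1|\geq\e_1/2\}$. Put
$$W(p,t)=vx_2+\chi\,(vx_1)\cos t,$$
and let $\mu(p)$ be the mean of $W^2$ over $t$. There is $\sigma>0$ such that $\mu\geq2\sigma^2$ wherever $\chi=1$ or $|vx_2|\geq\e$. Choose smooth functions $F_1,F_2\geq0$ on $\R$ with zero sets $(-\infty,\sigma^2]$ and $[2\sigma^2,\infty)$. The mean over $t$ of $F_1(W^2)+F_2(\mu)$ is positive. It is bounded below, since it depends only on the bounded quantities $vx_2$ and $\chi\,vx_1$. Divide this function by its mean to obtain a function $M(p,t)$ of mean one. Then $M=1$ where $\chi=0$, and
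\begin{equation}\label{good}
\mu\geq2\sigma^2\mbox{ and }M\neq0\quad\Longrightarrow\quad|W|>\sigma.
\end{equation}
In (\ref{theta}) take
$$U=\omega^{-1}\chi\sin(\omega\phi)X_2+\eta Y_1,\qquad
\zeta=\frac{\theta(v)}{\omega\,vx_1}\int_0^{\omega\phi}(M(p,t)-1)\,dt.$$
The new value of $\theta(v)$ is $\theta(v)M(p,\omega\phi)+u-\eta\,vx_1$, where $u=O(1/\omega)$ is independent of $\eta$ and supported in the support of $\chi$. Set $\eta=u/vx_1$. The new value of $vx_2$ is $W(p,\omega\phi)+O(1/\omega)$. By (\ref{good}), the points in question become $\sigma/2$-good.

These maps do not change $vx_1$, and they change $vx_2$ only where $|vx_1|\geq\e_1/2$. So after the last color every point is $\e_2$-good for some $\e_2>0$, and $|vx_1|+|vx_2|$ is still bounded below.\medskip

\noindent{\bf Step 3: Making $v$ horizontal.} Now $\theta(v)/vx_2$ extends by zero to a tame function supported in $\{|vx_2|\geq\e_2\}$. Split it among the colors. For each piece $b$ choose a cutoff $\chi$, equal to $1$ on the support of $b$, supported in the balls of that color and in $\{|vx_2|\geq\e_2/2\}$. Use the phase $x_2$, with $\zeta=0$ and
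$$U=\omega^{-1/2}\big(\chi\sin(\omega\phi)X_1+2b\cos(\omega\phi)Y_1\big)+\eta Y_2.$$
As in Lemma \ref{twist}, $\theta(v)$ changes by $-b\,vx_2+u-\eta\,vx_2$, where $u=O(\omega^{-1/2})$ is independent of $\eta$ and supported in the support of $\chi$. Set $\eta=u/vx_2$. After the last color, $\theta(v)=0$. These maps do not change $vx_2$, and they change $vx_1$ only where $|vx_2|\geq\e_2/2$. So $|vx_1|+|vx_2|$ remains bounded below.\medskip

\noindent{\bf Step 4: Making the $w_j$ horizontal.} Write $\theta(w_j)=\sum_{i\geq3}b_i\,w_jx_i$ and split each $b_i$ among the colors. We remove one term $b\,w_jx_i$ at a time while keeping $v$ horizontal.

Identify the span of $X_1,Y_1,X_2,Y_2$ with $\C^2$, with a complex structure $J$ such that $[U,U']=\langle JU,U'\rangle Z$. The component of $v$ in this space is $\varrho z$, where $z=(z_1,z_2)$ is a unit vector and $\varrho$ has a positive lower bound. Let $E=(-\bar z_2,\bar z_1)$ and $E'=-JE$. Then $[E',E]=Z$, and both $E$ and $E'$ commute with $z$ and $Jz$. Let $\chi$ be a cutoff in the balls of the given color, equal to $1$ on the support of $b$. Use the phase $x_i$, with $\zeta=0$ and
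$$U_0=\omega^{-1/2}\big(\chi\sin(\omega\phi)E+2b\cos(\omega\phi)E'\big),\qquad U=U_0+tJz+\sum_{l\geq3}\eta_lY_l.$$
Since $U$ commutes with $Jz$ and with the $Y_l$, $l\geq3$, no derivative of $t$ or $\eta$ occurs in (\ref{theta}). As $vx_l=0$ for $l\geq3$, the condition that $v$ stay horizontal is
$$\varrho t=\tfrac12\,\theta\big([U_0+tJz,\ vU_0+t\,v(Jz)]\big).$$
Both $U_0$ and $vU_0$ are $O(\omega^{-1/2})$, because $v\phi=0$. By the implicit function theorem this quadratic equation has a unique small solution. It has the form $t=\omega^{-1}F_\omega(p,\omega\phi)$, with $F_\omega$ uniformly tame and supported in the support of $\chi$.

With this choice, $\theta(w_j)$ changes by
$$-b\,w_jx_i+u_j-\sum_{l\geq3}\eta_l\,w_jx_l,$$
where $u_j=O(\omega^{-1/2})$ is independent of $\eta$. Solve the linear system for $\eta$ that cancels the $u_j$. The result is a fast map. It changes $\varrho z$ by only $O(\omega^{-1/2})$, so we can go on to the next term. After the last term, $v$ and all the $w_j$ are horizontal.
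\end{proof}

\begin{thebibliography}{WY}

\bibitem[DP]{DP} T. Dymarz and I. Peng, \emph{Bilipschitz maps of boundaries of certain negatively curved homogeneous spaces}, arXiv:0912.3591.

\bibitem[G1]{G1} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[G2]{G2} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem[H]{H} E. Heintze, \emph{On homogeneous manifolds of negative curvature}, Math. Ann. 211 (1974).

\bibitem[He]{He} L. Hern\'andez, \emph{K\"ahler manifolds and $1/4$-pinching}, Duke Math. J. 62 (1991).

\bibitem[N]{N} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem[P1]{P1} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).

\bibitem[P2]{P2} P. Pansu, \emph{Cohomologie $L^p$ et pincement}, Comment. Math. Helv. 83 (2008), 327--357.

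\bibitem[P3]{P3} P. Pansu, \emph{Pincement du plan hyperbolique complexe}, arXiv:1103.4460.

\bibitem[WY]{WY} S. Wenger and R. Young, \emph{Constructing H\"older maps to Carnot groups}, preprint, 2018.

\bibitem[X]{X} X. Xie, \emph{Large scale geometry of negatively curved $\R^n\rtimes\R$}, Geom. Topol. 18 (2014).

\bibitem[YZ]{YZ} S.-T. Yau and F. Zheng, \emph{Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold}, Invent. Math. 103 (1991).

\end{thebibliography}
\end{document}
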